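\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dr}{\partial}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\kh}{\hat{\kappa}}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{df}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

\title{Convex cores are determined by their induced metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
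\maketitle

\begin{abstract}
We prove Thurston's conjecture that a convex co-compact hyperbolic 3-manifold is
determined by the induced metric on the boundary of its convex core. The boundary
may be compressible. Away from the Fuchsian locus we also prove infinitesimal
rigidity, so that the induced metric is a $C^1$ coordinate on the deformation
space. The proof extends the volume argument behind the rigidity of circle patterns
to convex cores with no given triangulation. The sum over the cells of a
triangulation is replaced by an average, built from the Patterson--Sullivan
measure, over all ideal tetrahedra with vertices in the limit set.

\bigskip
\begin{center}{\bf R\'esum\'e}\end{center}

Nous d\'emontrons la conjecture de Thurston selon laquelle une vari\'et\'e
hyperbolique convexe co-compacte de dimension 3 est d\'etermin\'ee par la
m\'etrique induite sur le bord de son c\oe ur convexe. Hors du lieu fuchsien, nous
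obtenons aussi la rigidit\'e infinit\'esimale. La preuve utilise la concavit\'e du
volume, en moyenne sur tous les t\'etra\`edres id\'eaux dont les sommets sont dans
l'ensemble limite.
\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Motivations}

\paragraph{From circle patterns to convex cores.}
In \cite{cpss}, Schlenker classifies hyperideal circle patterns on surfaces with
cone points. The main step is a rigidity statement. It is obtained by cutting a
3-dimensional object into hyperideal polyhedra, whose volumes are strictly concave
functions of their dihedral angles. For ideal polyhedra this method is due to
Br\"agger \cite{bragger} and Rivin \cite{rivin}.

Suppose that the pattern is strictly hyperideal and lies on a hyperbolic surface
without cone points. The first doubling in \cite[section 7]{cpss} then produces the
convex core of a convex co-compact hyperbolic manifold. Its boundary is bent along
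one closed geodesic for each pair of adjacent circles, and the bending angle is
their intersection angle; see also \cite{hcp}. These convex cores are special, in
that they come with a decomposition into polyhedra. Our aim is to make the volume
argument work without such a decomposition, and to apply it to the rigidity of
arbitrary convex cores.

\paragraph{Two conjectures of Thurston.}
The boundary of a convex core carries a hyperbolic metric and a measured bending
lamination \cite{thurston,EM}. Thurston conjectured that each of the two determines
the manifold.

The possible bending laminations were described by Bonahon and Otal \cite{BO} and
by Lecuire \cite{lecuire}. Uniqueness for laminations with closed leaves was proved
in \cite{BO}, using the rigidity theorem of Hodgson and Kerckhoff \cite{HK}, and
uniqueness in general by Dular and Schlenker \cite{DS}.

For the induced metric, existence follows from the work of Sullivan and of Epstein
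and Marden \cite{EM}, or from that of Labourie \cite{labourie}. Bonahon
\cite{bonahon} proved that the induced metric is a $C^1$ function of the hyperbolic
structure. Uniqueness theorems were obtained for other kinds of convex boundary, by
Schlenker \cite{hmcb} in the smooth strictly convex case and by Prosanov
\cite{prosanov} for generic polyhedral metrics. They do not apply to the convex
core itself, for which uniqueness has, to our knowledge, remained open. We prove it
here.

\paragraph{About the proof.}
Suppose that the convex core is bent along a pants decomposition, with lengths
$l_j$ and angles $\theta_j$. Choi and Series \cite{CS} showed that the quadratic
form $\sum_j\dot\theta_j\dot l_j$, which is a multiple of the Hessian of the
volume, is definite. This is the earlier result closest to ours. It is qualitative,
and gives no information on nondegeneracy when the pants decomposition becomes long
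and converges to a general lamination.

We bound this quadratic form from below, independently of the pants decomposition.
The bound is an average of the Hessians of the volumes of ideal tetrahedra. We then
express the quadratic form through the pull-back of the Weil--Petersson form by the
induced metric. That pull-back is continuous by Bonahon's theorem, so the bound
passes to the limit.

\paragraph{Origin of the averaging construction.}
Replacing a triangulation by a measure on simplices is the smearing idea of Gromov
and Thurston \cite{thurston}. Equivariant families of measures at infinity are used
for rigidity by Besson, Courtois and Gallot \cite{BCG}, and our differential forms
are those of Whitney \cite{whitney}. The positivity on which we rely was suggested
by the convex hull construction of Epstein and Penner \cite{EP}, applied to a
random family of horoballs as in ideal Poisson--Voronoi tessellations
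\cite{IPVT,FMW}. No probability is needed in the proofs.

\subsection{Definitions}

\paragraph{Convex co-compact metrics.}
Throughout, $M$ is the interior of a compact, connected, oriented 3-manifold with
non-empty boundary $S$. We assume that every component of $S$ has genus at least
$2$, and that $M$ has a convex co-compact hyperbolic metric. Let $\CC$ be the space
of these metrics up to isotopy. Let $\cT$ be the Teichm\"uller space of $S$, and
$\ML$ the space of measured laminations on $S$. All three spaces are homeomorphic
to $\R^{2d}$, where $d=-\frac32\chi(S)\geq3$.

Given $g\in\CC$, we write $(M,g)=H^3/\Gamma$. We denote by $\Lambda\subset S^2$ the
limit set of $\Gamma$, by $K\subset H^3$ its convex hull, and by $C=K/\Gamma$ the
convex core.

\begin{df}
We denote by $\mu(g)\in\cT$ the {\bf induced metric} on $\dr C$, and by
$\beta(g)\in\ML$ its bending lamination. The metric $g$ is {\bf Fuchsian} if
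$\Lambda$ lies in a circle, and $\cF\subset\CC$ is the set of Fuchsian metrics.
\end{df}

If $g$ is Fuchsian then $C$ is a surface. As usual, $\dr C$ then consists of the
two sides of $C$, glued along the boundary of $C$ if there is one.

\paragraph{Metrics of pants type.}
The estimates will be made at the following special points.

\begin{df}
A metric $g\in\CC\setminus\cF$ is {\bf of pants type} if the support of $\beta(g)$
is a pants decomposition $\gamma_1,\dots,\gamma_d$ of $S$. A vector $u\in T_g\CC$
is then {\bf real} if the complex lengths of all the $\gamma_j$ have real
derivatives in the direction $u$. These derivatives are denoted by $\dot l_j$.
\end{df}

A real deformation keeps the pairs of pants totally geodesic at first order. The
dihedral angle at $\gamma_j$ therefore has a first-order variation $\dot\theta_j$,
which is defined precisely in (\ref{eq:theta}).

\subsection{Main results}

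\paragraph{Global rigidity.}
The first statement is Thurston's conjecture on the induced metric.

\begin{thm}\label{tm:main}
The map $\mu:\CC\to\cT$ is a homeomorphism. In particular, each hyperbolic metric
on $S$ is induced on the boundary of the convex core by exactly one convex
co-compact metric on $M$, up to isotopy.
\end{thm}

For the product of a surface and a line, this is a counterpart of the simultaneous
uniformization theorem of Bers.

\begin{cor}
Let $m_+,m_-$ be two points in the Teichm\"uller space of a closed oriented surface
of genus at least $2$. There is a unique marked quasifuchsian manifold whose convex
core has induced metric $m_+$ on its upper boundary and $m_-$ on its lower boundary.
\end{cor}

\paragraph{Infinitesimal rigidity.}
Theorem \ref{tm:main} is deduced from a first-order statement.

\begin{thm}\label{tm:inf}
The differential of $\mu$ is invertible at every point of $\CC\setminus\cF$.
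\end{thm}

Thus $\mu$ restricts to a $C^1$ diffeomorphism from $\CC\setminus\cF$ to
$\cT\setminus\mu(\cF)$. Fuchsian metrics have to be excluded here, see section
\ref{se:remarks}.

\paragraph{A uniform estimate.}
Theorem \ref{tm:inf} rests in turn on the following bound. Fix any continuous norm
on $T\CC$.

\begin{thm}\label{tm:uniform}
For each compact set $X\subset\CC\setminus\cF$ there is $c>0$ with the following
property. If $g\in X$ is of pants type, for any pants decomposition, and if
$u\in T_g\CC$ is real, then
$$\Big|\sum_{j=1}^d\dot\theta_j\,\dot l_j\Big|\geq c\,\|u\|^2~.$$
\end{thm}

\section{Outline of the proof}

\subsection{A deformation method}

As in \cite{cpss}, we combine infinitesimal rigidity with a compactness statement.
There are five steps.
\begin{enumerate}
\item A vector $u\in T_g\CC$ deforms each ideal tetrahedron with vertices in
$\Lambda$. The concavity of the volume gives the tetrahedron a non-negative energy.
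Counted with the sign of the orientation, this energy is the coboundary of a
bounded invariant function on ideal triangles (section 3).
\item The Patterson--Sullivan measure turns functions on simplices into
differential forms. These forms live on a convex domain which contains $H^3$ and
extends into de Sitter space. The signed energy becomes an exact 3-form of constant
sign (section 4).
\item For a real deformation of a metric of pants type, the boundary term in the
Stokes formula tends to $\pm\sum_j\dot\theta_j\dot l_j$. This proves Theorem
\ref{tm:uniform} (section 5).
\item That sum is the Weil--Petersson symplectic pairing of $d\mu(u)$ and
$d\mu(iu)$. Metrics of pants type are dense, and Theorem \ref{tm:inf} follows
(section 6).
\item The map $\mu$ is proper, and $\cF$ has codimension at least $3$. A covering
argument gives Theorem \ref{tm:main} (section 7).
\end{enumerate}

\subsection{Results which are used}

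\begin{itemize}
\item[(A)] {\it Deformation theory} (see \cite{marden,sullivan2}). The conformal
structure at infinity defines a homeomorphism $\CC\to\cT$. The holonomy identifies
$\CC$ locally with the $PSL_2(\C)$ character variety of $M$. This makes $\CC$ a
complex manifold of dimension $d$, with $T_g\CC=H^1(\Gamma,\fg)$, where
$\fg=\mathfrak{sl}_2(\C)$. If the holonomy representations of the metrics $g'$ near
$g$ are chosen to depend holomorphically on $g'$, their limit sets are the images
of $\Lambda$ under equivariant homeomorphisms $\phi_{g'}$, with $\phi_g$ the
identity. The point $\phi_{g'}(\xi)$ is continuous in $(g',\xi)$ and holomorphic in
$g'$.

\item[(B)] {\it Regularity} \cite{bonahon,KS}. The map $\mu$ is $C^1$, and $\beta$
is continuous.

\item[(C)] {\it The bending theorem} \cite{DS}. The map $\beta$ is injective on
$\CC\setminus\cF$. We use this only to show that metrics of pants type are dense.

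\item[(D)] {\it Bounds on the bending} \cite{BC}. The length of $\beta(g)$ for
$\mu(g)$ is bounded above in terms of $\chi(S)$ and of a lower bound on the
injectivity radius of $\mu(g)$. The conformal structure at infinity is the image of
$(\mu(g),\beta(g))$ under the grafting map $\cT\times\ML\to\cT$, which is
continuous \cite{KT}.

\item[(E)] {\it Twists} \cite{kerckhoff,wolpert}. Let $t_\gamma$ be the
infinitesimal left twist along a simple closed geodesic $\gamma$. If $c$ is a
closed geodesic, then $dl_c(t_\gamma)=\sum\langle v,w\rangle$, the sum being over
the transverse intersections of $c$ and $\gamma$. Here $w$ is the unit tangent to
$c$, and $v$ is the unit tangent to $\gamma$, oriented as the boundary of the side
from which $c$ arrives. The Weil--Petersson symplectic form $\omega$ can be
normalized so that $\omega(\cdot,t_\gamma)=dl_\gamma$ for all $\gamma$.

\item[(F)] {\it The Patterson--Sullivan measure} \cite{sullivan1}. There are
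$\alpha\in(0,2]$ and a probability measure $\nu$ on $\Lambda$, without atoms, such
that $\nu(\gamma A)=\int_A|\gamma'|^\alpha d\nu$ for all $\gamma\in\Gamma$ and all
Borel sets $A$.
\end{itemize}

\section{Some hyperbolic geometry}

In sections 3 to 5 we fix $g\in\CC\setminus\cF$ and $u\in T_g\CC$. Constants may
depend on both, unless otherwise stated.

\subsection{Killing fields and deformations}

\paragraph{Killing fields.}
We view elements of $\fg$ both as Killing fields of $H^3$ and as holomorphic vector
fields on $S^2$. For $x\in H^3$, let $|\cdot|_x$ be the visual metric on $S^2$ seen
from $x$, and let $\|\kappa\|_x=\max_\xi|\kappa(\xi)|_x$.

Let $v$ be a unit tangent vector at $x$. Choose a half-space model in which $x$ is
at height $1$ above $0$ and $v$ points to $\infty$. For
$\kappa=(c_0+c_1z+c_2z^2)\dr_z$, set
$$J(\kappa,v)=c_1~.$$
This is complex linear in $\kappa$, odd in $v$, and invariant under the geodesic
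flow. Its real part is $\langle\kappa(x),v\rangle$. Its imaginary part is the
angular velocity of $\kappa$ around the geodesic through $v$. If $\xi_\pm$ are the
ends of that geodesic, then $\|\kappa\|_x$ is comparable to
\begin{equation}\label{eq:norm}
|\kappa(\xi_-)|_x+|J(\kappa,v)|+|\kappa(\xi_+)|_x~.
\end{equation}
On unit vectors based near $x$, the function $J(\kappa,\cdot)$ is Lipschitz with
constant $O(\|\kappa\|_x)$.

\paragraph{The deformation of the limit set.}
Differentiating the holonomy in the direction $u$ gives a cocycle
$\tau:\Gamma\to\fg$. It defines an affine action
$\gamma\cdot\kappa=\gamma_*\kappa+\tau(\gamma)$ of $\Gamma$ on $\fg$.
Differentiating the maps $\phi_{g'}$ of (A) gives a continuous vector field $V$
along $\Lambda$, with $V=\gamma_*V+\tau(\gamma)$ for all $\gamma\in\Gamma$. The
vector $iu$ corresponds to $i\tau$ and $iV$.

Using a partition of unity on $M$, choose a smooth map $\kh:H^3\to\fg$ with
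$\kh(\gamma x)=\gamma\cdot\kh(x)$. There is a constant $c_0$ such that
\begin{equation}\label{eq:bounded}
|V(\xi)-\kh(x)(\xi)|_x\leq c_0\quad\text{and}\quad\|d\kh(v)\|_x\leq c_0
\end{equation}
for all $x\in K$, $\xi\in\Lambda$ and unit vectors $v$ at $x$. Indeed both
quantities are continuous and $\Gamma$-invariant, and $K/\Gamma$ is compact. We set
$$\ell(v)=\re J(d\kh(v),v)~.$$
This is a smooth, even, $\Gamma$-invariant function on the unit tangent bundle. Its
integral over a geodesic segment from $x$ to $x'$, with direction $v$, is
$\re J(\kh(x')-\kh(x),v)$. In particular its integral over a closed geodesic
$\gamma$ is $\re J(\tau(\gamma),v)$, which is the variation of the length of
$\gamma$.

\subsection{The energy of an ideal tetrahedron}

Consider four points $\xi_0,\dots,\xi_3\in\Lambda$ which are not on a circle. They
span an ideal tetrahedron, whose three pairs of opposite edges have interior
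dihedral angles $\vartheta_1,\vartheta_2,\vartheta_3$, of sum $\pi$. Move the
vertices with velocity $V$, and define the {\it energy}
$$E(\xi_0,\dots,\xi_3)=2\sum_{k=1}^3\cot\vartheta_k\;\dot\vartheta_k^2~.$$
This is $-2$ times the Hessian of the volume. The next lemma is the concavity
property of \cite{bragger,rivin}.

\begin{lemma}\label{lm:tetra}
We have $E\geq0$, with equality only if the cross-ratio of the vertices is constant
at first order. Choose a horosphere at each vertex, moving in any way with that
vertex, and let $L_e$ be the signed distance between the horospheres along the edge
$e$. Then $E=\sum_e\dot\vartheta_e\dot L_e$.
\end{lemma}

\begin{proof}
Eliminate $\dot\vartheta_3=-\dot\vartheta_1-\dot\vartheta_2$. The matrix of $E/2$
has positive diagonal entries $\cot\vartheta_k+\cot\vartheta_3$, $k=1,2$. Its
determinant is $\sum_{j<k}\cot\vartheta_j\cot\vartheta_k=1$. So it is positive
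definite, and the angles are local coordinates for the cross-ratio.

If $e,e'$ are the edges with angle $\vartheta_k$, then
$L_e+L_{e'}=2\log\sin\vartheta_k+c$, with $c$ independent of $k$. This is the law
of sines in the link of a vertex. Differentiate, multiply by $\dot\vartheta_k$, and
sum over $k$.
\end{proof}

\subsection{A bounded primitive of the energy}

\paragraph{Integrals along triangles.}
Let $f$ be an oriented geodesic triangle with finite or ideal vertices, and let $G$
be an odd function on the unit tangent bundle. Remove a horoball at each ideal
vertex, and integrate $G$ along the remaining part of $\dr f$, with respect to arc
length. We write $\oint_fG$ for the limit as the horoballs shrink.

\begin{lemma}\label{lm:triangle}
Suppose that, over the points of $f$ at distance $\rho$ from its incenter, $G$ and
its derivative are bounded by $A(1+\rho)$. Then $\oint_fG$ exists, and is bounded
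by a universal multiple of $A$.
\end{lemma}

\begin{proof}
The points of contact with the inscribed circle cut $\dr f$ into three pairs of
segments or rays, each pair running to one vertex. Consider the two points of a
pair at distance $\rho$ from the points of contact. The oriented tangent vectors at
these points are opposite, up to an error $O(e^{-\rho})$ in the unit tangent
bundle. Since $G$ is odd, the sum of its two values is $O(A(1+\rho)e^{-\rho})$.
\end{proof}

\paragraph{The primitive.}
Let $f=(\xi_0,\xi_1,\xi_2)$ be a triple of distinct points of $\Lambda$, which we
identify with an ideal triangle in $K$. Let $\kappa_f\in\fg$ be the unique field
which agrees with $V$ at the three vertices. Writing $x$ for the base point of $v$,
define
\begin{equation}\label{eq:Phi}
\Phi(f)=\oint_f\im J\big(\kappa_f-\kh(x),v\big)\,\ell(v)~.
\end{equation}
We use the coboundary operator
$\delta\Psi(\xi_0,\dots,\xi_{k+1})=\sum_j(-1)^j\Psi(\xi_0,\dots,\widehat{\xi_j},\dots,\xi_{k+1})$.

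\begin{prop}\label{pr:primitive}
The function $\Phi$ is bounded, continuous, alternating and $\Gamma$-invariant. On
quadruples which are not on a circle, $\delta\Phi=\pm E$, where the sign depends
only on the orientation of the tetrahedron and changes with it.
\end{prop}

\begin{proof}
Let $x\in\dr f$ be at distance $\rho$ from the incenter. We claim that
$\|\kappa_f-\kh(x)\|_x=O(1+\rho)$, uniformly in $f$. Seen from a point of contact
with the inscribed circle, the three vertices are uniformly separated. So at such a
point the claim follows from (\ref{eq:bounded}). Now move $x$ along a side. For
$\kappa=\kappa_f-\kh(x)$, the first and last terms of (\ref{eq:norm}) stay bounded,
and the middle term varies at a bounded rate, again by (\ref{eq:bounded}). This
proves the claim. The same bound holds inside $f$, since each point of $f$ is at
bounded distance from $\dr f$.

Lemma \ref{lm:triangle} now shows that $\Phi$ is bounded, and dominated convergence
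shows that it is continuous. It is alternating because the integrand is odd, and
invariant because $\kappa_{\gamma f}=\gamma\cdot\kappa_f$.

Consider a tetrahedron, and use the same four horoballs to truncate all its faces.
An edge $e$ lies in two faces $f,f'$, which induce opposite orientations on it. Let
$v$ orient $e$ as a side of $f$. The terms in $\kh$ cancel, and the contribution of
$e$ to $\delta\Phi$ is
$$\im J(\kappa_f-\kappa_{f'},v)\int_e\ell~,$$
where the integral is over the truncated edge. The first factor is the relative
angular velocity of the two faces. It equals $\pm\dot\vartheta_e$, with the same
sign for the six edges, and this sign is determined by the orientation.

At the vertex $\xi_k$, choose one of the three edges. Let $x_k$ be its truncation
point and $v$ its direction. By (\ref{eq:norm}) and (\ref{eq:bounded}) there is
$\kappa_k\in\fg$ with
$$\kappa_k(\xi_k)=V(\xi_k)~,\qquad J(\kappa_k,v)=J(\kh(x_k),v)~,\qquad
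\|\kappa_k-\kh(x_k)\|_{x_k}=O(1)~.$$
As the horoball shrinks, the three unit vectors pointing to $\xi_k$ at the
truncation points become arbitrarily close. So the second equality also holds for
the two other edges and their truncation points, up to $o(1)$. Move the horosphere
at $\xi_k$ by $\kappa_k$. For the edge $e$ from $\xi_j$ to $\xi_k$ we obtain
$$\dot L_e=\re J(\kappa_k-\kappa_j,v)=\int_e\ell+o(1)~.$$
The result follows from Lemma \ref{lm:tetra}.
\end{proof}

\section{Averaging over the limit set}

\subsection{From simplices to differential forms}

\paragraph{The dual domain.}
We use the hyperboloid model $H^3\subset\R^{3,1}$. A point $\xi\in S^2$ is
identified with the light-like vector $(1,\xi)$, and we set
$\lambda_\xi(y)=-\langle\xi,y\rangle$. Let
$$\cY=\{y\in\R^{3,1}~:~\lambda_\xi(y)>0\text{ for all }\xi\in\Lambda\}/\R_{>0}~.$$
This is an open convex domain of dimension $3$. It contains $H^3$, and it is
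invariant under $\Gamma$. With $\alpha$ and $\nu$ as in (F), define measures on
$\Lambda$ by
$$\nu_y=\lambda_\xi(y)^{-\alpha}\,\nu~,\qquad N(y)=\nu_y(\Lambda)~,\qquad
p_y=\nu_y/N(y)~.$$
Since $\lambda_{\gamma\xi}(\gamma y)=|\gamma'(\xi)|\lambda_\xi(y)$, we have
$\gamma_*\nu_y=\nu_{\gamma y}$. So $N$ is invariant, and $p_y$ is an equivariant
family of probability measures parametrized by $\cY$. Its derivative in a direction
$Y$ is
\begin{equation}\label{eq:dp}
\dr_Yp=-\alpha\Big(\dr_Y\log\lambda_\xi-\int\dr_Y\log\lambda_\eta\;p(d\eta)\Big)p~.
\end{equation}
Hence, for every constant $c$, its total variation satisfies
\begin{equation}\label{eq:tv}
\|\dr_Yp\|\leq2\alpha\int|\dr_Y\log\lambda_\xi-c|\;p(d\xi)~.
\end{equation}

\paragraph{The forms.}
Let $\Psi$ be a bounded Borel function on $\Lambda^{k+1}$. As $\nu$ has no atoms,
it need only be defined on tuples of distinct points. We associate to it the smooth
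$k$-form on $\cY$
$$\Psi^\sharp=\int_{\Lambda^{k+1}}\Psi(\xi_0,\dots,\xi_k)\;
p(\xi_0)\,dp(\xi_1)\wedge\dots\wedge dp(\xi_k)~,$$
where $d$ is the differential with respect to $y$. If $\Psi$ is invariant under a
subgroup of $\Gamma$, so is $\Psi^\sharp$. Moreover
\begin{equation}\label{eq:chain}
d(\Psi^\sharp)=(\delta\Psi)^\sharp~.
\end{equation}
Indeed $dp$ has total mass $0$, so the only term of $\delta\Psi$ which contributes
to the right-hand side is the one omitting $\xi_0$. For $k=2$ we have
\begin{equation}\label{eq:two}
|\Psi^\sharp(Y_1,Y_2)|\leq2\sup|\Psi|\;\|\dr_{Y_1}p\|\,\|\dr_{Y_2}p\|~.
\end{equation}

\subsection{Positivity}

The next lemma explains why no triangulation is needed: each tetrahedron is
automatically counted with its own orientation. We set $E=0$ on quadruples which
lie on a circle, and
$$D(y)=\frac{\alpha^3}{4}\int_{\Lambda^4}E(\xi_0,\dots,\xi_3)\,
\frac{|\det(\xi_0,\dots,\xi_3)|}{\lambda_{\xi_0}(y)\cdots\lambda_{\xi_3}(y)}\;
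p_y^{\otimes4}~\geq~0~.$$

\begin{lemma}\label{lm:positive}
We have $d\Phi^\sharp(Y_1,Y_2,Y_3)=\pm D(y)\det(y,Y_1,Y_2,Y_3)$, with the same sign
at all points of $\cY$.
\end{lemma}

\begin{proof}
By (\ref{eq:chain}), the left-hand side is the integral against $p_y^{\otimes4}$ of
$\delta\Phi\cdot\det\big(\dr_{Y_k}\log p(\xi_j)\big)_{1\leq j,k\leq3}$. Consider
the $4\times4$ matrix with rows
$$\big(1,\ \dr_{Y_1}\log p(\xi_j),\ \dr_{Y_2}\log p(\xi_j),\
\dr_{Y_3}\log p(\xi_j)\big)~,\qquad 0\leq j\leq3~.$$
Expand its determinant along the first column. Since $\delta\Phi$ is alternating,
the four terms have the same integral against $\delta\Phi\,p_y^{\otimes4}$. So the
$3\times3$ determinant may be replaced by one quarter of the $4\times4$
determinant. By (\ref{eq:dp}), and with $Y_0=y$, the latter is
$$(-\alpha)^3\,\frac{\det\big(\lambda_{\xi_j}(Y_k)\big)_{0\leq j,k\leq3}}
{\prod_j\lambda_{\xi_j}(y)}
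=\alpha^3\,\frac{\det(\xi_0,\dots,\xi_3)\,\det(y,Y_1,Y_2,Y_3)}
{\prod_j\lambda_{\xi_j}(y)}~.$$
Now $\det(\xi_0,\dots,\xi_3)$ vanishes when the four points are on a circle, and
otherwise its sign is the orientation of the tetrahedron. Apply Proposition
\ref{pr:primitive}.
\end{proof}

\begin{df}
The {\bf mean energy} of $u$ is $\cE(u)=\int_CD\,d\mathrm{vol}$, where $D$ is
restricted to $K\subset H^3$.
\end{df}

\begin{lemma}\label{lm:lower}
For each compact set $X\subset\CC\setminus\cF$ there is $c>0$ such that
$\cE(u)\geq c\|u\|^2$ for all $g\in X$ and all $u\in T_g\CC$.
\end{lemma}

\begin{proof}
The mean energy is quadratic in $u$. So it suffices to show that
$\liminf\cE(u_n)>0$ whenever $(g_n,u_n)\to(g,u)$ with $g\notin\cF$ and $u\neq0$.

We first find a quadruple $q\in\Lambda^4$ with $E(q)>0$ for the vector $u$. Fix a
triple $f$, and let $O$ be the circle through it. The set $\Lambda\cap O$ has empty
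interior in $\Lambda$. Otherwise its interior would contain the repelling fixed
point of an element of $\Gamma$, and iterating that element would show that
$\Lambda\subset O$. If $E$ vanished identically, Lemma \ref{lm:tetra} would give
$V=\kappa_f$ on $\Lambda\setminus O$, hence on $\Lambda$. Then $\tau$ would be a
coboundary, contrary to $u\neq0$.

After passing to a subsequence, the exponents $\alpha_n$ converge to some
$\alpha_\infty$, and the measures $\nu_n$ converge weakly to some $\nu_\infty$. The
limit satisfies the transformation rule in (F) for $\Gamma$, with exponent
$\alpha_\infty$. A non-elementary group preserves no probability measure on $S^2$,
so $\alpha_\infty>0$. The support of $\nu_\infty$ is closed and invariant, so it
contains $\Lambda$.

By (A) and the Cauchy formula, $V_n(\xi_n)\to V(\xi)$ whenever $\xi_n\in\Lambda_n$
and $\xi_n\to\xi$. So there is a neighborhood $U$ of $q$ in $(S^2)^4$ such that
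$E_n|\det|$ has a positive lower bound on $U\cap\Lambda_n^4$, independent of large
$n$. Also $\liminf\nu_n^{\otimes4}(U)\geq\nu_\infty^{\otimes4}(U)>0$. Finally, take
a small closed ball in the interior of $K$. For large $n$ it is contained in $K_n$
and embeds in the quotient. On this ball the functions $D_n$ have a uniform
positive lower bound.
\end{proof}

\section{The boundary term for metrics of pants type}

In this section $g$ is of pants type and $u$ is real. We prove the following
inequality. Together with Lemma \ref{lm:lower}, it gives Theorem \ref{tm:uniform}.

\begin{prop}\label{pr:flux}
$\cE(u)\leq\big|\sum_j\dot\theta_j\dot l_j\big|$.
\end{prop}

The constants in the proof depend on the pants decomposition. They only enter terms
which tend to zero.

\subsection{Faces and edges}

The boundary of $K$ is made of totally geodesic {\it faces}, which meet along the
lifts of the $\gamma_j$. We call these lifts {\it edges}. The dihedral angles are
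in $(0,\pi)$, and the stabilizer of an edge is generated by a pure translation.

Let $F$ be a face. Its stabilizer $\Gamma_F$ acts on it with quotient a compact
pair of pants. The limit set $\Lambda_F$ of $\Gamma_F$ is the intersection of
$\Lambda$ with the circle at infinity of the plane containing $F$. Let
$n_F\in\R^{3,1}$ be the outward unit normal of that plane. Then
$\lambda_\xi(n_F)\geq0$ on $\Lambda$, with equality exactly on $\Lambda_F$. Let
$\fg_F\subset\fg$ be the algebra of Killing fields preserving the plane. Then
$\fg=\fg_F\oplus i\fg_F$, and
\begin{equation}\label{eq:real}
\im J(\kappa,v)=0\qquad\text{if }\kappa\in\fg_F\text{ and }v\text{ is tangent to }F~.
\end{equation}

\begin{lemma}\label{lm:face}
There is a unique coset $\kappa_F+\fg_F$ which is invariant under the affine action
of $\Gamma_F$. Along $\Lambda_F$, the field $V-\kappa_F$ is tangent to the circle
containing $\Lambda_F$.
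\end{lemma}

\begin{proof}
The traces of the three boundary curves are coordinates on the character variety of
a pair of pants. So the variations of their complex lengths identify
$H^1(\Gamma_F,\fg)$ with $\C^3$, and $H^1(\Gamma_F,\fg_F)$ with $\R^3$. Since $u$
is real, the restriction of $\tau$ to $\Gamma_F$ is cohomologous to a cocycle with
values in $\fg_F$. This gives the coset. It is unique because $\Gamma_F$ fixes no
non-zero vector of $i\fg_F$.

The normal component of $V-\kappa_F$ is a continuous $\Gamma_F$-invariant vector
field along $\Lambda_F$. It vanishes at the fixed points of hyperbolic elements,
which are dense in $\Lambda_F$.
\end{proof}

Let $e$ be a lift of $\gamma_j$, between faces $F$ and $F'$. Let $v$ be its unit
tangent, oriented as part of $\dr F$. We define
\begin{equation}\label{eq:theta}
\dot\theta_j=\im J(\kappa_F-\kappa_{F'},v)~.
\end{equation}
By (\ref{eq:real}) this depends only on the two cosets. It does not depend on the
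lift, nor on the order of $F$ and $F'$. It is the relative angular velocity of the
two faces, that is, the variation of the dihedral angle, with a sign convention
common to all $j$.

\subsection{A domain of integration}

Let $0<\eps<1$ and $T\geq2/\eps$. Consider the convex pentagon
$$P=\{(a,b)\in\R_{\geq0}^2~:~\eps a\leq1+b,\ \ \eps b\leq1+a,\ \ a+b\leq T\}~.$$
We attach two kinds of pieces to $K$, and map them to $\cY$:
\begin{itemize}
\item for each face $F$, the piece $F\times[0,1/\eps]$, with
$(x,a)\mapsto y=x+an_F$;
\item for each edge $e=F\cap F'$, the piece $e\times P$, with
$(x,a,b)\mapsto y=x+an_F+bn_{F'}$.
\end{itemize}
The second kind is glued to the first along $b=0$ and along $a=0$. The quotient by
$\Gamma$ is a compact manifold with corners $W$, which is $C$ with a collar added.

On each piece the map to $\cY$ is an immersion. For small $a$ and $b$, the pieces
tile a collar of $K$ in $H^3$. So, by connectedness, the map is compatible with the
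orientations on every piece. Lemma \ref{lm:positive} and the Stokes formula give
\begin{equation}\label{eq:stokes}
\cE(u)\leq\Big|\int_Wd\Phi^\sharp\Big|=\Big|\int_{\dr W}\Phi^\sharp\Big|~.
\end{equation}

The {\it middle curves} $a=b=T/2$ cut $\dr W$ into pairs of pants $\Sigma_F$, one
for each orbit of faces. The surface $\Sigma_F$ is the quotient by $\Gamma_F$ of
the union of three parts:
\begin{itemize}
\item the {\it flat part} $F\times\{1/\eps\}$;
\item for each edge of $F$, the {\it slanted part}, where $\eps a=1+b$;
\item for each edge of $F$, the {\it top part}, where $a+b=T$ and $a\geq b$.
\end{itemize}
On the top part, $b\geq\eps T/4$. We will let $T\to\infty$ first, and then
$\eps\to0$.

\subsection{Concentration of the measures}

\paragraph{Near an edge.}
Parametrize an edge $e=F\cap F'$ by arc length, as $x(s)$, and let $\xi_\pm$ be its
ends. Each other point of $S^2$ has a unique light-like representative
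$\xi=x(r)+m$, where $m$ is a unit normal vector to $e$. We use these
representatives whenever we work near $e$. Set $A=\lambda_\xi(n_F)$ and
$B=\lambda_\xi(n_{F'})$. On $\Lambda$ we have $0\leq A,B\leq1$, and $A+B$ has a
positive lower bound because $n_F$ and $n_{F'}$ are independent. For
$y=x(s)+an_F+bn_{F'}$,
$$\lambda_\xi(y)=\cosh(r-s)+aA+bB~.$$
We have $\nu_y=\lambda_\xi(y)^{-\alpha}\nu'$ for a non-zero measure $\nu'$ on
$\Lambda\setminus\{\xi_\pm\}$ which does not depend on $y$. The stabilizer of $e$
translates $r$, and preserves $A$, $B$ and $\nu'$. Put
$$w(\xi)=\cosh(r-s)/\lambda_\xi(y)\in(0,1]~.$$

\begin{lemma}\label{lm:edge}
For $a\geq b\geq0$, we have $\int w\,p_y=O(1/\log(2+b))$. If $b\to\infty$ with
$a\geq b$ and $s$ bounded, then the $p_y$-mass of the complement of any
neighborhood of $\{\xi_-,\xi_+\}$ tends to $0$.
\end{lemma}

\begin{proof}
We may assume that $b$ is large. Write each integral against $\nu'$ as an integral,
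over a fundamental domain for the stabilizer of $e$, of a sum over an orbit. On an
orbit, $Q=aA+bB$ is constant and at least a fixed multiple of $b$. The values $r_k$
of $r-s$ form an arithmetic progression, whose step is the length of the closed
geodesic covered by $e$. Separating the terms with $\cosh r_k\leq Q$ from the
others, we find constants $c_1,c_2>0$ such that
$$\sum_k\frac1{(\cosh r_k+Q)^{\alpha}}\geq c_1\,Q^{-\alpha}\log Q~,\qquad
\sum_k\frac{\cosh r_k}{(\cosh r_k+Q)^{\alpha+1}}\leq c_2\,Q^{-\alpha}~.$$
This proves the first assertion. The terms of the first sum with $r_k$ in a fixed
bounded interval add up to $O(Q^{-\alpha})$, which proves the second.
\end{proof}

We have $|\dr_s\log\lambda_\xi|\leq w$. So, by (\ref{eq:tv}),
\begin{equation}\label{eq:ds}
\|\dr_sp\|=O\big(1/\log(2+b)\big)\qquad\text{for }a\geq b~.
\end{equation}
On the slanted part, $\lambda_\xi(y)=\cosh(r-s)-B+(1+b)(A/\eps+B)$. Differentiating
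along this part gives $|(1+b)\,\dr_b\log\lambda_\xi-1|\leq w$. Hence
\begin{equation}\label{eq:db}
\|\dr_bp\|=O\Big(\frac1{(1+b)\log(2+b)}\Big)\qquad\text{on the slanted part.}
\end{equation}
Both bounds are uniform in $\eps$ and $T$.

\paragraph{Near a face.}
When $y$ tends to the normal of a face, the measure spreads out along the limit set
of that face.

\begin{lemma}\label{lm:atoms}
Let $z\in\R^{3,1}$ represent a point of $\cY$. Every weak limit of $p_{n_F+\eps z}$
as $\eps\to0$ is supported in $\Lambda_F$ and has no atoms.
\end{lemma}

\begin{proof}
Use the coordinates attached to an edge of $F$. The measure $\nu'$ has infinite
mass, being invariant under a translation, and $A\leq1$. So
$N(n_F+\eps z)\to\infty$ by monotone convergence. Outside any neighborhood of
$\Lambda_F$, the measures $\nu_{n_F+\eps z}$ have bounded mass. Hence a weak limit
$q$ is supported in $\Lambda_F$.

Suppose that $q$ has an atom $\xi$, of mass $q_0>0$. Let $\gamma\in\Gamma_F$ satisfy
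\begin{equation}\label{eq:closer}
\lambda_\xi(\gamma^{-1}z)<\lambda_\xi(z)~.
\end{equation}
Since $\gamma$ fixes $n_F$, we have
$\gamma^{-1}_*p_{n_F+\eps z}=p_{n_F+\eps\gamma^{-1}z}$, and the normalizing factors
$N$ at the two points are equal. By (\ref{eq:closer}),
$\gamma^{-1}_*p_{n_F+\eps z}\geq p_{n_F+\eps z}$ on a neighborhood of $\xi$ which
does not depend on $\eps$. In the limit, $q(\{\gamma\xi\})\geq q_0$.

All orbits of $\Gamma_F$ in $\Lambda_F$ are infinite. By compactness there is a
finite set $H\subset\Gamma_F$ such that $H\eta$ has more than $1/q_0$ elements for
every $\eta\in\Lambda_F$. Since $\xi$ is a conical limit point of $\Gamma_F$, there
are $\sigma_k\in\Gamma_F$ for which the light-like vectors $\sigma_k\xi$ tend to
$0$. For large $k$, every $\gamma\in H\sigma_k$ satisfies (\ref{eq:closer}). So $q$
has more than $1/q_0$ atoms of mass at least $q_0$, which is impossible.
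\end{proof}

\subsection{Computation of the boundary term}

We will split $\Phi$ into two functions, treated in the next two lemmas.

\begin{lemma}\label{lm:vanish}
Let $\Psi$ be a bounded, continuous, $\Gamma_F$-invariant function on triples of
distinct points of $\Lambda$, which vanishes on triples in $\Lambda_F$. Then
$$\lim_{\eps\to0}\ \limsup_{T\to\infty}\int_{\Sigma_F}|\Psi^\sharp|=0~.$$
\end{lemma}

\begin{proof}
Along the segment $a+b=T$ of the top part,
$|\dr_b\log\lambda_\xi|\leq1/b\leq4/(\eps T)$, and $b$ ranges in an interval of
length at most $T$. By (\ref{eq:tv}), (\ref{eq:two}) and (\ref{eq:ds}), the top
part contributes $O\big(1/(\eps\log(2+\eps T/4))\big)$. This tends to $0$ as
$T\to\infty$.

On the other parts, $y$ is proportional to $n_F+\eps z$. Here $z=x$ on the flat
part, and $z=(x(s)+bn_{F'})/(1+b)$ on the slanted part. Extend the slanted part to
all $b\geq0$. We are left with an integral over a parameter surface which depends
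neither on $\eps$ nor on $T$.

For a tangent vector $Y$ to this surface, $\lambda_\xi(n_F)\geq0$ gives
$$|\dr_Y\log\lambda_\xi(n_F+\eps z)|\leq|\lambda_\xi(\dr_Yz)|/\lambda_\xi(z)~.$$
On compact subsets of the surface, this is bounded independently of $\xi$ and
$\eps$. By (\ref{eq:dp}), the integrand at a given point is therefore at most a
constant times $\int|\Psi|\,p_{n_F+\eps z}^{\otimes3}$. This tends to $0$ with
$\eps$. Indeed, by Lemma \ref{lm:atoms}, every weak limit of the product measures
is carried by triples of distinct points of $\Lambda_F$, where $\Psi$ is continuous
and zero.

The integrand is uniformly bounded on the flat part, which is compact modulo
$\Gamma_F$. On the slanted part it is $O\big(1/((1+b)\log^2(2+b))\big)$, by
(\ref{eq:two}), (\ref{eq:ds}) and (\ref{eq:db}). This is integrable in $b$, so
dominated convergence applies.
\end{proof}

\begin{lemma}\label{lm:exact}
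Let $h$ be a smooth, odd, $\Gamma_F$-invariant function on the unit tangent bundle
of $H^3$, with compact support modulo $\Gamma_F$. Let $I_h(f)=\oint_fh$. Then, for
each $\eps$,
$$\lim_{T\to\infty}\int_{\Sigma_F}I_h^\sharp=\int_{\dr F/\Gamma_F}h~.$$
\end{lemma}

\begin{proof}
For $x\in H^3$, let $\Psi_x(\xi_0,\xi_1)=\oint_{(x,\xi_0,\xi_1)}h$. By Lemma
\ref{lm:triangle} this is bounded uniformly in $x$. Moreover $\delta\Psi_x=I_h$.

Fix $o\in H^3$. Let $G(x,\xi)$ be the difference of the integrals of $h$ along the
rays from $x$ to $\xi$ and from $o$ to $\xi$. It is defined by truncating both rays
at the same horosphere and passing to the limit. Rays to $\xi$ approach each other
exponentially, so $G$ is smooth in $x$, with derivatives continuous in $(x,\xi)$.
The 1-forms $\zeta_\xi=d_xG(\cdot,\xi)$ do not depend on $o$, and form a
$\Gamma_F$-equivariant family. If $\xi$ is either end of the geodesic through a
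unit vector $v$, then, since $h$ is odd,
\begin{equation}\label{eq:zeta}
\zeta_\xi(v)=-h(v)~.
\end{equation}
We also have $\Psi_x(\xi_0,\xi_1)=\Psi_o(\xi_0,\xi_1)+G(x,\xi_0)-G(x,\xi_1)$.

On the universal cover of $\Sigma_F$, both $y$ and the foot point $x\in F$ are
continuous and piecewise smooth. Consider there the 1-form
$$\Theta=\Psi_o^\sharp-d\Big(\int G(x,\xi)\,p_y(d\xi)\Big)
=\Psi_x^\sharp-\int\zeta_\xi(dx)\,p_y(d\xi)~.$$
In the last expression, $\Psi_x^\sharp$ is computed at each point with the value of
$x$ at that point. The first expression and (\ref{eq:chain}) show that
$d\Theta=I_h^\sharp$. The second shows that $\Theta$ is $\Gamma_F$-invariant. So
$\int_{\Sigma_F}I_h^\sharp$ is the integral of $\Theta$ over the three middle
curves which bound $\Sigma_F$.

On a middle curve $a=b=T/2$, so $\Psi_x^\sharp(\dr_s)\to0$ by (\ref{eq:ds}). By
Lemma \ref{lm:edge}, $p_y$ concentrates at the two ends of the edge. Hence
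$\Theta(\dr_s)\to h(x'(s))$ by (\ref{eq:zeta}), uniformly in $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:flux}]
For a face $F$, choose a smooth $\Gamma_F$-equivariant map
$\kh_F:H^3\to\kappa_F+\fg_F$. Choose also a smooth $\Gamma_F$-invariant function
$\chi_F$, equal to $1$ on $F$ and compactly supported modulo $\Gamma_F$. Make these
choices for one face in each orbit, and transport them by $\Gamma$. Set
$$h_F(v)=\chi_F(x)\,\im J\big(\kh_F(x)-\kh(x),v\big)\,\ell(v)~.$$
If $f$ has its vertices in $\Lambda_F$, then $f\subset F$, and
$\kappa_f\in\kappa_F+\fg_F$ by Lemma \ref{lm:face}. By (\ref{eq:Phi}) and
(\ref{eq:real}),
$$\Phi(f)-I_{h_F}(f)=\oint_f\im J\big(\kappa_f-\kh_F(x),v\big)\,\ell(v)=0~.$$
Apply Lemma \ref{lm:vanish} to $\Phi-I_{h_F}$ and Lemma \ref{lm:exact} to $h_F$.
From (\ref{eq:stokes}) we get
$$\cE(u)\leq\Big|\sum_F\int_{\dr F/\Gamma_F}h_F\Big|~,$$
the sum being over the orbits of faces.

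Each $\gamma_j$ occurs twice in this sum, with opposite orientations. Let
$e=F\cap F'$ be a lift, with $v$ as in (\ref{eq:theta}). By (\ref{eq:real}),
$$h_F(v)+h_{F'}(-v)=\im J\big(\kh_F(x)-\kh_{F'}(x),v\big)\,\ell(v)
=\dot\theta_j\,\ell(v)~.$$
The integral of $\ell$ over $\gamma_j$ is $\dot l_j$. This proves the proposition,
and with it Theorem \ref{tm:uniform}.
\end{proof}

\section{Infinitesimal rigidity}

\subsection{The variation of the induced metric}

Let $g$ be of pants type. We need the differential of $\mu$ in the direction $iu$,
with $u$ real. In this direction the faces do not stay flat. The next lemma shows
that the edges nevertheless stay very close to the boundary.

\begin{lemma}\label{lm:close}
Let $(g_t)$ be a smooth path in $\CC$ with $g_0=g$, and let $C_t$ be its convex
core. For small $t\neq0$, the curve $\gamma_j$ is homotopic in $\dr C_t$ to a curve
whose lifts to $H^3$ stay within distance $t^2$ of the corresponding axes.
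\end{lemma}

\begin{proof}
Normalize the holonomy so that one axis $e$ of $\gamma_j$ does not depend on $t$.
As in section 5.3, write $\xi=x(r)+m(\varphi)$, where $\varphi$ is the angle around
$e$, measured from the inner bisector of $K$. The dihedral angle is less than
$\pi$, so there is $\eta>0$ such that $|\varphi|\leq\pi/2-3\eta$ on
$\Lambda\setminus\{\xi_\pm\}$.

At time $t$, $\gamma_j$ acts by $(r,\varphi)\mapsto(r+l_t,\varphi+\psi_t)$, with
$\psi_t=O(t)$. The limit set $\Lambda_t$ depends continuously on $t$. So, for small
$t$, its points with $0\leq r\leq l_t$ satisfy $|\varphi|\leq\pi/2-2\eta$. By
invariance, there is $c>0$ such that its points with $|r|\leq c/|t|$ satisfy
$|\varphi|\leq\pi/2-\eta$.

The normal field $n(s)=m(\pi+s\psi_t/l_t)$ along $e$ is invariant under $\gamma_j$.
Let $0\leq s\leq l_t$, and let $t$ be small. Then
$$\langle\xi,\,n(s)+|t|^3x(s)\rangle<0\qquad\text{for all }\xi\in\Lambda_t~.$$
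Indeed, if $|r|\leq c/|t|$ or $\xi=\xi_\pm$, then $\langle\xi,n(s)\rangle\leq0$.
Otherwise $\langle\xi,n(s)\rangle\leq1<|t|^3\cosh(r-s)$. On the other hand, the
point $\cosh(t^2)\,x(s)+\sinh(t^2)\,n(s)$ has positive product with
$n(s)+|t|^3x(s)$. So it lies outside the convex hull of $\Lambda_t$.

These points form a closed curve in $M\setminus C_t$. Project it to the nearest
point of $C_t$. The projection is 1-Lipschitz and fixes the axis, so the image
stays within $t^2$ of it. To identify its homotopy class, push the curve to
infinity along the rays directed by $n(s)$. By convexity it remains outside $C_t$.
The resulting curve in the conformal boundary depends continuously on $t$, and at
$t=0$ it represents $\gamma_j$.
\end{proof}

The next statement is a simple instance of the first-order analysis in
\cite{bonahon}. We deduce it from (B).

\begin{prop}\label{pr:twist}
If $u$ is real, then $dl_{\gamma_j}(d\mu(u))=\dot l_j$ for all $j$, and
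$d\mu(iu)=\sum_j\dot\theta_j\,t_{\gamma_j}$.
\end{prop}

\begin{proof}
Along any smooth path $(g_t)$ through $g$, the length of $\gamma_j$ for $\mu(g_t)$
is at least its length in $(M,g_t)$, with equality at $t=0$. Both are
differentiable, so their derivatives at $0$ agree. This proves the first assertion,
and shows that $dl_{\gamma_j}(d\mu(iu))=0$.

The differentials of the lengths of simple closed curves span the cotangent space
of $\cT$. It remains to compute $dl_c(d\mu(iu))$ for a simple closed geodesic $c$
which crosses the $\gamma_j$. Let $(g_t)$ be tangent to $iu$. A lift of $c$ to the
universal cover of its component of $\dr C$ develops in $H^3$ as a periodic broken
geodesic. Its vertices $x_k$ lie on edges $e_k$, and the segment $[x_k,x_{k+1}]$
lies in a face $F_k$. Let $e_k(t)$ be the corresponding axes for $g_t$. Let
$\mathcal L(t)$ be the least length of one period of a broken geodesic with
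vertices on the $e_k(t)$, periodic under the holonomy of $c$ for $g_t$.

Consecutive axes are disjoint and not asymptotic, so the minimizers stay in a
compact set. At $t=0$ all competitors lie on $\dr K$. The unique minimizer is
therefore $c$, and $\mathcal L(0)=l_c(\mu(g))$. It follows that $\mathcal L$ is
differentiable at $0$, and that $\mathcal L'(0)$ can be computed by moving the
$x_k$ in any smooth periodic way with $x_k(t)\in e_k(t)$.

We claim that
\begin{equation}\label{eq:broken}
l_c(\mu(g_t))\geq\mathcal L(t)-O(t^2)~.
\end{equation}
In the universal cover of the relevant component of $\dr C_t$, consider the lifts
of the curves of Lemma \ref{lm:close} which correspond to the $e_k$. Consecutive
ones are disjoint, being close to disjoint axes. Each separates the next one from
the negative end of the lifted geodesic $c$. So the points where this geodesic
first meets them come in the order of $k$, and they form a periodic sequence. Each
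is within $t^2$ of the corresponding $e_k(t)$, which proves (\ref{eq:broken}).
Equality holds at $t=0$, and $t$ may have either sign. Hence
$dl_c(d\mu(iu))=\mathcal L'(0)$.

By Lemma \ref{lm:face} there are $\kappa_k,\kappa'_k\in\kappa_{F_k}+\fg_{F_k}$
which agree with $V$ at the ends of $e_k$ and of $e_{k+1}$ respectively. Choose
them periodically. Since the limit set moves with velocity $iV$, we may give $x_k$
the velocity $(i\kappa_k)(x_k)$. The field $\kappa_{k+1}-\kappa'_k$ vanishes at
both ends of $e_{k+1}$. Let $v$ orient $e_{k+1}$ as part of $\dr F_k$, and let
$\gamma_j$ be the curve covered by $e_{k+1}$. By (\ref{eq:theta}),
$$(i\kappa_{k+1})(x_{k+1})=(i\kappa'_k)(x_{k+1})+\dot\theta_j\,v~.$$
The fields $i\kappa_k$ and $i\kappa'_k$ differ from the Killing field
$i\kappa_{F_k}$ by elements of $i\fg_{F_k}$. By (\ref{eq:real}), such elements are
normal to $F_k$ along $F_k$. So only the term $\dot\theta_jv$ changes the length of
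$[x_k,x_{k+1}]$. It changes it by $\dot\theta_j\langle v,w\rangle$, where $w$ is
the direction of the segment at $x_{k+1}$. Summing over a period and using (E), we
get $\mathcal L'(0)=\sum_j\dot\theta_j\,dl_c(t_{\gamma_j})$.
\end{proof}

\subsection{Proof of Theorem \ref{tm:inf}}

By (B), $\Omega=\mu^*\omega$ is a continuous 2-form on $\CC$. Let $u,u'$ be real
vectors at a metric of pants type. Proposition \ref{pr:twist} and (E) give
\begin{equation}\label{eq:omega}
\Omega(u,iu)=\sum_j\dot\theta_j\dot l_j~,\qquad\Omega(iu,iu')=0~,
\end{equation}
the second equality because the $\gamma_j$ are disjoint.

The set $\cF$ is closed, since limit sets vary continuously. By (B), (C) and
invariance of domain, $\beta$ is an open map from $\CC\setminus\cF$ to $\ML$.
Weighted multicurves are dense in $\ML$, and each is a limit of weighted pants
decompositions. So metrics of pants type are dense in $\CC\setminus\cF$.

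Let $g\in\CC\setminus\cF$, and let $g_n\to g$ be metrics of pants type. The real
vectors at $g_n$ are defined by $d$ real linear equations in a space of real
dimension $2d$. So they contain a subspace $R_n$ of dimension $d$. After passing to
a subsequence, $R_n$ converges to a $d$-dimensional real subspace
$R\subset T_g\CC$. By (\ref{eq:omega}), Theorem \ref{tm:uniform} and the continuity
of $\Omega$, there is $c>0$ such that
$$|\Omega(u,iu)|\geq c\|u\|^2\quad\text{and}\quad\Omega(iu,iu')=0
\qquad\text{for all }u,u'\in R~.$$

Suppose that $u,u'\in R$ and $d\mu(u+iu')=0$. Then
$0=\Omega(u+iu',iu)=\Omega(u,iu)$, so $u=0$. Next $d\mu(iu')=0$ gives
$\Omega(u',iu')=0$, so $u'=0$. Thus $(u,u')\mapsto d\mu(u+iu')$ is injective on
$R\times R$, and $d\mu$ has rank $2d$ at $g$.\qed

\section{Compactness and proof of the main result}

\subsection{Compactness}

\begin{lemma}\label{lm:proper}
The map $\mu$ is proper.
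\end{lemma}

\begin{proof}
Suppose that $\mu(g)$ stays in a compact subset of $\cT$. By (D) the length of
$\beta(g)$ is bounded, so $\beta(g)$ stays in a compact subset of $\ML$. Grafting
is continuous, so the conformal structure at infinity stays in a compact set. By
(A), so does $g$.
\end{proof}

\subsection{The Fuchsian locus}

Call a subset of $\CC$ or of $\cT$ {\it small} if it is covered by countably many
$C^1$ images of manifolds of dimension $d$. In $\R^{2d}$, almost every translate of
a smooth arc or disk misses a given small set, because $d+2<2d$. So a closed small
subset of a connected $2d$-manifold has dense and connected complement. In
$\R^{2d}$ the complement is also simply connected.

\begin{lemma}\label{lm:fuchsian}
The set $\cF$ is small, and it meets each fiber of $\mu$ in an at most countable
set.
\end{lemma}

\begin{proof}
Near any point of $\CC$, some $d$ of the functions
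$(\tr\gamma)^2=\tr(\gamma^2)+2$, with $\gamma\in\pi_1M$, are holomorphic
coordinates. At a Fuchsian metric, $\gamma^2$ is a pure translation along a
geodesic of the invariant plane. So these coordinates are real on $\cF$, and $\cF$
is small.

For $g\in\cF$, the closed geodesic $\gamma^2$ lifts to one side of $C$. Its length
is therefore the least $\mu(g)$-length of a closed curve on $S$ which is homotopic
to $\gamma^2$ in $M$. Thus $\mu(g)$ determines $\tr(\gamma^2)$ up to sign. So each
of the coordinate charts above contains only finitely many Fuchsian points of a
given fiber.
\end{proof}

\subsection{Proof of Theorem \ref{tm:main}}

By (B) and Lemmas \ref{lm:proper} and \ref{lm:fuchsian}, the set $\mu(\cF)$ is
closed and small. Let $Z=\mu^{-1}(\mu(\cF))$. This set is closed. It is also small,
because $\cF$ is small and $\mu$ is a local $C^1$ diffeomorphism outside $\cF$, by
Theorem \ref{tm:inf}. The map
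$$\mu:\CC\setminus Z\to\cT\setminus\mu(\cF)$$
is a proper local homeomorphism, hence a covering. Its source is connected and its
target is simply connected, so it is a homeomorphism. In particular the image of
$\mu$ is dense, and by properness $\mu$ is onto.

Let $m\in\cT$. The fiber $\mu^{-1}(m)$ is compact. It is at most countable, by
Theorem \ref{tm:inf} and Lemma \ref{lm:fuchsian}. If it has more than one point, it
is disconnected. It is then covered by two disjoint open sets $U_1,U_2$, both of
which meet it. By properness there is an open ball $B$ around $m$ with
$\mu^{-1}(B)\subset U_1\cup U_2$. The set $\mu^{-1}(B)\setminus Z$ is homeomorphic
to $B\setminus\mu(\cF)$, so it is connected. It is dense in $\mu^{-1}(B)$, so it
meets both $U_1$ and $U_2$. This is a contradiction.

Hence $\mu$ is a continuous proper bijection, that is, a homeomorphism.\qed

\section{A remark and some open questions}\label{se:remarks}

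\paragraph{Fuchsian metrics are not infinitesimally rigid.}
Let $M$ be the product of a closed surface and a line, and let $g$ be Fuchsian.
Every closed curve has the same length on $\dr C$ as in $M$. As in the proof of
Proposition \ref{pr:twist}, the two lengths have the same derivative at $g$. If $u$
is tangent to $\cF$, all real lengths in $M$ are stationary in the direction $iu$.
So $d\mu(iu)=0$, and the inverse of the homeomorphism $\mu$ is not differentiable
at $\mu(g)$.

\paragraph{General laminations.}
We computed the boundary term only for metrics of pants type. Lemmas \ref{lm:edge}
and \ref{lm:atoms} use the stabilizers of the edges and faces, and these are
trivial for a generic lamination. A direct computation in that case would make the
proof independent of the theorem of Dular and Schlenker.

\paragraph{Cusps and cone singularities.}
The compactness of $C$ is used in (\ref{eq:bounded}), so the proof does not cover
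geometrically finite manifolds with cusps. Nor does it cover convex cores with
singular lines, such as those attached in \cite{cpss} to circle patterns with cone
points. There the holonomy need not be discrete, and it is not clear what should
replace the Patterson--Sullivan measure.

\end{document}
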